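\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[theorem]{Remark}

\newcommand{\gp}[1]{\langle #1\rangle}

\begin{document}
\title{On words with marginal subgroups of finite index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $w(G)$ and $w^*(G)$ be the verbal and the marginal subgroups defined in a group $G$ by a word $w$. We construct a word $w$ and a $2$-generated torsion-free group $G$ such that $w^*(G)$ has index $4$ in $G$, while $w(G)$ is infinite. This settles, in the negative, the last open one of P.~Hall's three problems on verbal and marginal subgroups. The example comes from a theorem which allows one to prescribe the values of $w$ in central extensions of a fixed group. We also obtain a relatively free group with a nontrivial divisible verbal subgroup, and a relatively free group of rank $2$ which has a finitely generated Schur multiplier but no finite presentation. These answer questions of N.R.~Brumberg (1969) and G.~Baumslag (1973).
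\end{abstract}

\section{Introduction}

A group word $w=w(x_1,\dots,x_k)$ defines two characteristic subgroups in every group $G$. The {\it verbal subgroup} $w(G)$ is generated by the values of $w$. The {\it marginal subgroup} $w^*(G)$ consists of the elements $a$ such that
$$w(g_1,\dots,g_ia,\dots,g_k)=w(g_1,\dots,g_i,\dots,g_k)$$
for all $g_1,\dots,g_k\in G$ and all $i$. For the commutator $[x,y]=xyx^{-1}y^{-1}$ these are the derived subgroup and the center. Each of the equalities $w(G)=\{1\}$ and $w^*(G)=G$ means that $w=1$ is an identity of $G$.

By Schur's theorem, a group whose center has finite index has a finite derived subgroup. In the 1950s P.~Hall proposed three conjectures relating the finiteness properties of $w(G)$ and $w^*(G)$ for an arbitrary word (see \cite{T66} and \cite{KN}, Problem 2.45).

\begin{enumerate}
\item[(a)] If $w$ takes finitely many values in $G$, then $w(G)$ is finite.
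\item[(b)] If $w^*(G)$ has finite index in $G$, then $w(G)$ is finite, and its order divides a power of this index.
\item[(c)] If $G$ satisfies the maximal condition for subgroups and $w(G)$ is finite, then $w^*(G)$ has finite index.
\end{enumerate}

Conjecture (c) was refuted by Ashmanov and Olshanskii \cite{AO}, and conjecture (a) by Ivanov \cite{I}. Kleiman \cite{Kl} showed that the divisibility claim in (b) can fail. The finiteness claim in (b), which is the direct analogue of Schur's theorem, is weaker than (a). It holds for outer commutator words \cite{T64}, for groups all of whose quotients are residually finite \cite{T66}, and for linear groups \cite{M}. In general it has remained undecided, and it is recorded as open in the 2026 edition of the Kourovka Notebook (\cite{KN}, Problem 2.45(b)).

We show that it is false.

\begin{theorem}\label{main}
There exist a word $w(x,y)$ and a $2$-generated torsion-free group $G$ such that $w^*(G)$ has index $4$ in $G$ and $w(G)$ is an infinite cyclic group.
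\end{theorem}

The index cannot be smaller. In fact one can say exactly for which finite quotients the analogue of Schur's theorem is true.

\begin{theorem}\label{Q}
Let $Q$ be a finite group.

(1) If $Q$ is not cyclic, then there exist a word $w(x,y)$, a finitely generated torsion-free group $G$ and a normal subgroup $H\le w^*(G)$ such that $G/H\cong Q$ and $w$ takes exactly two values in $G$, namely $1$ and a central element of infinite order.

(2) If $Q$ is cyclic, then $w(G)$ is finite for every word $w$ and every group $G$ having a normal subgroup $H\le w^*(G)$ with $G/H\cong Q$.
\end{theorem}

Statement (1) is deduced from Theorem \ref{values}, which describes the maps that a certain word can induce on central extensions of a certain group. Another choice of such a map answers a question of N.R.~Brumberg (\cite{KN}, Problem 3.5): ``Can a subgroup of a relatively free group be radicable? In particular, can a verbal subgroup of a relatively free group be radicable?'' Here a group is {\it radicable}, or divisible, if each of its elements has roots of all degrees.

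\begin{theorem}\label{div}
There is a variety of groups whose free groups of rank at least $2$ have nontrivial central verbal subgroups isomorphic to direct sums of copies of $\mathbb Q$.
\end{theorem}

Our last result also concerns central extensions, but its proof is separate and short. G.~Baumslag asked whether a relatively free group of rank $2$ which is not finitely presented must have an infinitely generated Schur multiplier (\cite{KN}, Problem 4.11).

\begin{theorem}\label{mult}
There is a relatively free group of rank $2$ which is not finitely presented and whose Schur multiplier is finitely generated.
\end{theorem}

\begin{rk}
We use Olshanskii's theory of graded presentations \cite{O89}. The facts needed for Theorems \ref{main}--\ref{div} are listed in Lemma \ref{book}. Our word is modelled on the identity studied in Chapter 9 of \cite{O89}, and central extensions of aspherical groups were already applied to Hall's problems in \cite{AO} and \cite{I}. In particular, Ivanov's word also takes just two values. For conjecture (b) one needs more: the choice between the two values has to be made in a finite quotient. The idea of letting a finite quotient decide how each relator is treated is borrowed from Boatman and Olshanskii \cite{BO}, who chose the exponents of the periods in this way to prove that the product ${\cal B}_p{\cal B}_p$ of Burnside varieties is not finitely based for large primes $p$.
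\end{rk}

\begin{rk}
If $w$ takes finitely many values in a residually finite group, then a normal subgroup of finite index separating these values is marginal. So for residually finite groups the finiteness claim in (b) is equivalent to (a). Whether it holds in this class is a well-known question (see \cite{J} and \cite{S}), and we do not settle it here.
\end{rk}

\section{Auxiliary words}\label{words}

Fix positive integers $e,h,K,n$ such that $h$ is divisible by $4$, $h\ge 8$ and $n\ge Kh$. For $k=1,\dots,h$ put
$$n_k=e(n+k),\qquad
\varepsilon_k=\begin{cases}\ \ 1,& k\equiv 1,2 \pmod 4,\\ -1,& k\equiv 3,0\pmod 4,\end{cases}$$
and consider the word
\begin{equation}\label{W}
W(a,b)=b^{\varepsilon_1}a^{n_1}b^{\varepsilon_2}a^{n_2}\cdots b^{\varepsilon_h}a^{n_h}.
\end{equation}
The exponent sum of $b$ in it is $0$, and that of $a$ is $s=n_1+\dots+n_h>1$. Note that for integers $l,l'$ with $1\le |l|,|l'|\le K$,
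\begin{equation}\label{ln}
ln_k=l'n_{k'}\quad\mbox{implies}\quad l=l'\mbox{ and }k=k'.
\end{equation}
Indeed, $l$ and $l'$ have the same sign, and $(|l|-|l'|)n=|l'|k'-|l|k$ is less than $n$ in absolute value.

Let $A,B$ be elements of a group, let $1\le|l|\le K$ and $\theta=\pm1$. We regard $W(A^l,B)^{\theta}$ as a cyclic sequence of $2h$ {\it syllables}, in which the $B$-syllables $B^{\theta\varepsilon_k}$ alternate with the $A$-syllables $A^{\theta ln_k}$. A {\it fragment} of size $t$ is a sequence
$$T_0A^{u_1}T_1\cdots A^{u_t}T_t$$
of consecutive syllables, where the $T_j$ are $B$-syllables. We say that it {\it matches} another fragment $T'_0A^{u'_1}T'_1\cdots A^{u'_t}T'_t$ if there are integers $a_j,b_j$ such that
\begin{equation}\label{match}
T'_j=A^{a_j}T_jA^{b_j}\quad(0\le j\le t),\qquad
b_{j-1}+u'_j+a_j=u_j\quad(1\le j\le t).
\end{equation}

\begin{lemma}\label{frag}
Let $A\ne1$ be an element of a torsion-free group. Assume that
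\begin{equation}\label{mal}
A^aTA^b=T\mbox{ and }T\notin\gp A\quad\mbox{imply}\quad a=b=0.
\end{equation}
Let $B,B'\notin\gp A$, and suppose that a fragment of size $t\ge4$ of $W(A^l,B)^{\theta}$ matches a fragment of $W(A^{l'},B')^{\theta'}$. Then

(1) $l=l'$, $\theta=\theta'$, and the two fragments occupy the same positions in their cyclic sequences;

(2) $B'$ is conjugate to $B$ by a power of $A$, and if $B'=B$, then all the $a_j$ and $b_j$ in (\ref{match}) are zero.
\end{lemma}

\proof
Observe first that $B^{-1}\notin\gp AB\gp A$. If $B^{-1}=A^aBA^b$, then $T=BA^a$ satisfies $T^2=A^{a-b}$. So $T$ commutes with $A^{a-b}$, and $a=b$ by (\ref{mal}). Then $T^2=1$, whence $T=1$ and $B\in\gp A$, a contradiction.

Write $T_j=B^{\eta_j}$ and $T'_j=(B')^{\eta'_j}$ with $\eta_j,\eta'_j=\pm1$. The equality for $T'_0$ gives $B'=A^aB^{\sigma}A^b$ for some integers $a,b$ and $\sigma=\pm1$. By the observation, $\eta_j=\sigma\eta'_j$ for all $j$. By (\ref{mal}), the pair $(a_j,b_j)$ equals $(a,b)$ if $\eta'_j=1$, and equals $(-b,-a)$ if $\eta'_j=-1$. Hence
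\begin{equation}\label{shift}
u_j=u'_j+\tfrac12(\eta'_{j-1}+\eta'_j)(a+b).
\end{equation}

The signs $\eta'_j$ change at every second step. So for some $j\in\{1,2\}$ they change both at $j$ and at $j+2$, and then $u_j=u'_j$ and $u_{j+2}=u'_{j+2}$ by (\ref{shift}). Let $u_j=\theta ln_k$ and $u'_j=\theta'l'n_{k'}$. By (\ref{ln}), $\theta l=\theta'l'$ and $k=k'$. The exponents $u_{j+2}$ and $u'_{j+2}$ correspond to the indices $k+2\theta$ and $k+2\theta'$, taken modulo $h$. These indices are also equal by (\ref{ln}), and so $\theta=\theta'$ since $h\ge8$. This proves (1).

As the positions coincide, we have $\sigma=1$ and $u_j=u'_j$ for all $j$. Now (\ref{shift}), applied where the sign does not change, gives $a+b=0$. Thus $B'=A^aBA^{-a}$, and if $B'=B$, then $a=0$ by (\ref{mal}).
\endproof

\section{Construction of torsion-free groups}\label{graded}

We recall the scheme of \cite{O89}, \S25, in the case where there are no relators of the form $A^{n_A}$. It depends on large parameters
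$$1\ll\alpha^{-1}\ll h=\delta^{-1}\ll\zeta^{-1}\ll d\ll n,$$
each of which is chosen sufficiently large in comparison with the preceding ones. We take them to be integers, with $h$ divisible by $4$, and put $K=100\zeta^{-1}$. In particular, $K\ge 2h$ and $n\ge Kh$.

Let $F=G(0)$ be a free group of finite rank $r\ge2$. The length of a word $X$ in its basis is denoted by $|X|$, and $X\equiv Y$ means that two words are identical. Suppose that a quotient $G(i-1)$ of $F$ and the periods of ranks less than $i$ have been defined. A nonempty word is {\it simple in rank} $i-1$ if in $G(i-1)$ it is conjugate neither to a power of such a period nor to a power of a shorter word. Choose a maximal set of words of length $i$, simple in rank $i-1$, no one of which is conjugate in $G(i-1)$ to another one or to the inverse of another one. Its members are the {\it periods of rank} $i$. The group $G(i)$ is obtained from $G(i-1)$ by imposing, for each period $A$ of rank $i$, a set of relators of the form
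\begin{equation}\label{rel}
T_1A^{u_1}T_2A^{u_2}\cdots T_hA^{u_h}.
\end{equation}
The quotient of $F$ by the relators of all ranks is denoted by $G(\infty)=F/N$.

Fragments of the cyclic words (\ref{rel}) and of their inverses are defined as in Section \ref{words}. The presentation satisfies {\it condition} $R$ if the following holds for the relators of every rank $i$.

\begin{enumerate}
\item[R1.] $u_k\ge n$ for all $k$.
\item[R2.] $u_j/u_k\le 1+\delta/2$ for all $j,k$.
\item[R3.] $|T_k|<di$, and $T_k$ is not equal in $G(i-1)$ to a shorter word.
\item[R4.] $T_k\notin\gp A$ in $G(i-1)$.
\item[R5.] The relator is not a proper power in $F$. If $V\equiv A^{u_{k-1}}T_k\cdots T_{k+t}A^{u_{k+t}}$ is a cyclic subword of it with $t\ge\alpha^{-1}-4$, and $VV_1$, $VV_2$ are cyclic shifts of it, then $V_1\equiv V_2$.
\item[R6.] Suppose that a fragment of size $t\ge\alpha^{-1}-2$ of a relator matches, in $G(i-1)$, a fragment of a relator with the same period or of the inverse of such a relator. Then they are the same fragment of the same relator; in particular, the case of an inverse does not occur.
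\end{enumerate}

\begin{lemma}\label{book}
Let the presentation of $G(i)$ satisfy condition $R$, where $0\le i\le\infty$.

(1) (\cite{O89}, Theorems 26.4 and 26.5) The group $G(i)$ is torsion-free, and the centralizer of each of its nontrivial elements is cyclic. If $i=\infty$, then each element is conjugate to a power of a period.

(2) (\cite{O89}, Lemma 25.18) If $i<\infty$ and $A$ is simple in rank $i$, then $A$ satisfies (\ref{mal}) in $G(i)$.

(3) (\cite{O89}, Lemmas 25.19 and 25.21) Let $i=\infty$, let $C$ be a period, let $k>K$, and let $Y$ not commute with $C^k$. Then a simultaneous conjugation in $G(\infty)$ takes the pair $([C^k,Y],C^k)$ to a pair $(A^l,B)$, where $A$ is a period, $1\le|l|\le K$ and $|B|<d|A|$.

(4) (\cite{O89}, Lemma 25.1 and Theorem 31.1) If $i=\infty$, then $N/[N,F]$ is a free abelian group, and the relators form a basis of it.
\end{lemma}

In \cite{O89}, the word $Y$ in (3) is taken to be shortest in its double coset $\gp{C^k}Y\gp{C^k}$. This is no restriction, since changing $Y$ within the double coset only conjugates the pair. Statement (3) also holds for $k<-K$, because $[C^{-k},Y]=C^{-k}[C^k,Y]^{-1}C^k$.

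Now we choose the relators. Fix $e\ge1$, and let $W$ be the word (\ref{W}). Given a period $A$ of rank $i$, consider the elements of $G(i-1)\setminus\gp A$ represented by words of length less than $di$. Two of them are put in the same class if they are conjugate in $G(i-1)$ by a power of $A$. Let ${\cal Y}_A$ contain one shortest word from every class. The relators with period $A$ are
\begin{equation}\label{our}
W(A^l,B),\qquad B\in{\cal Y}_A,\quad 1\le|l|\le K.
\end{equation}
For $l<0$ we replace this word by a cyclic shift of its inverse, so that it has the form (\ref{rel}) with positive exponents.

\begin{lemma}\label{R}
The presentation with the relators (\ref{our}) satisfies condition $R$.
\end{lemma}

\proof
We use induction on the rank $i$. By Lemma \ref{book} (1), (2), we may apply Lemma \ref{frag} to a period $A$ of rank $i$ in the group $G(i-1)$.

Conditions R1, R3 and R4 hold by the choice of the relators. The ratios in R2 do not exceed $1+h/n\le1+\delta/2$. Condition R6 follows from Lemma \ref{frag}, since different words of ${\cal Y}_A$ are not conjugate by a power of $A$.

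For the first part of R5 we use the theorem of Baumslag and Steinberg \cite{BS}: if a word $v(a,b)$ is neither primitive nor a proper power, and $v(A,B)$ is a proper power in a free group, then $A$ and $B$ commute. The word $v=W(a^l,b)$ is not primitive because its exponent sums are $ls$ and $0$. It is not a proper power because the $n_k$ are distinct. Finally, $A$ and $B$ do not commute, even in $G(i-1)$, by (\ref{mal}).

It remains to consider an arbitrary occurrence of the word $V$ from R5 in the cyclic relator $P$, and to show that it is the displayed one. Write each $A$-syllable of $V$ as a product of factors $A$. Call a factor {\it regular} if, in the given occurrence, it lies inside an $A$-syllable of $P$. It then coincides with one of the factors $A$ of that syllable, since the word $A$ is not a proper power. The $B$-syllables are shorter than $d|A|$, and the $A$-syllables have length at least $n|A|$. Hence among any $d+2$ consecutive factors there is a regular one.

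The regular factors of one $A$-syllable of $V$ all lie in one syllable of $P$. Otherwise two of them would lie in neighbouring $A$-syllables of $P$, and the subword between them would give $A^aB^{\pm1}A^b\equiv A^c$, contrary to R4. For the same reason, regular factors of two neighbouring $A$-syllables of $V$ cannot lie in one syllable of $P$. Such factors can be chosen at distance less than $(3d+2)|A|<n|A|$, and so they lie in neighbouring $A$-syllables of $P$.

Thus the consecutive $A$-syllables $A^{u_j}$ of $V$ are assigned to consecutive $A$-syllables $A^{u'_j}$ of $P$. Let $T_j$ and $T'_j$ be the $B$-syllables following them. Choose a regular factor in $A^{u_j}$, preceded by $c_j$ factors in $A^{u_j}$ and by $c'_j$ factors in $A^{u'_j}$. Reading from one chosen factor to the next one, we get
$$A^{u_j-c_j}T_jA^{c_{j+1}}\equiv A^{u'_j-c'_j}T'_jA^{c'_{j+1}}.$$
This is (\ref{match}) with $a_j=u_j-c_j-u'_j+c'_j$ and $b_j=c_{j+1}-c'_{j+1}$. By Lemma \ref{frag}, the two fragments have the same position in $P$, and $c_{j+1}=c'_{j+1}$. Hence the two occurrences of $V$ coincide.
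\endproof

Denote by $\Gamma=\Gamma(r,e)=F/N$ the resulting group $G(\infty)$, and by $C(X)$ the centralizer of an element $X$ in $\Gamma$.

\begin{lemma}\label{Gamma}
(1) Every $r$-generated group of exponent dividing $e$ is a homomorphic image of $\Gamma$.

(2) Nontrivial commuting elements of $\Gamma$ have the same centralizer. If $X^k=Y^k$ with $k\ne0$, then $X=Y$.

(3) If $X$ and $Y$ do not commute in $\Gamma$ and $k\ne0$, then $[X^k,Y]$ and $X^k$ do not commute either.
\end{lemma}

\proof
(1) The numbers $n_k$ are divisible by $e$, and $\varepsilon_1+\dots+\varepsilon_h=0$. So $W=1$ is an identity in such a group.

(2) Centralizers of nontrivial elements are abelian, which gives the first claim. If $X^k=Y^k\ne1$, then both $X$ and $Y$ lie in the infinite cyclic group $C(X^k)$, and so $X=Y$. If $X^k=Y^k=1$, then $X=Y=1$.

(3) Otherwise $X^k$ commutes with $YX^kY^{-1}$. By (2), the element $Y$ then normalizes the infinite cyclic group $C(X)$, and so $Y^2\in C(X)$. Since $Y^2\ne1$, we get $C(Y)=C(Y^2)=C(X)$, a contradiction.
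\endproof

\section{Main construction}\label{mc}

Put $m=K+1$ and define
\begin{equation}\label{w}
w(x,y)=W([x^m,y],x^m).
\end{equation}
Both exponent sums of $w$ are zero. Hence in a central extension of $\Gamma$ the value $w(g,g')$ depends only on the images of $g$ and $g'$ in $\Gamma$.

We call two noncommuting pairs of elements of $\Gamma$ {\it equivalent} if one of them is $(X,Y)$ and the other is simultaneously conjugate to $(X,YZ)$ for some $Z\in C(X)$.

Consider the group $E=F/[N,F]$. It is a central extension of $\Gamma$ with kernel $M=N/[N,F]$. For $X,Y\in\Gamma$, denote by $\omega(X,Y)$ the value of $w$ on preimages of $X$ and $Y$ in $E$. The following lemma is the main step.

\begin{lemma}\label{indep}
(1) If $X$ and $Y$ commute, then $\omega(X,Y)=1$.

(2) If they do not commute, then $\omega(X,Y)$ belongs to $M$ and depends only on the equivalence class of $(X,Y)$.

(3) The elements of $M$ corresponding to the different equivalence classes are linearly independent over $\mathbb Z$.
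\end{lemma}

\proof
The preimage in $E$ of a cyclic subgroup of $\Gamma$ is abelian. By Lemma \ref{book} (1), commuting elements of $\Gamma$ generate a cyclic subgroup, and so their preimages commute too. This proves (1), since $W(1,b)=1$. It also shows that the value of $[x^m,y]$ in $E$ does not change when $Y$ is replaced by $YZ$ with $Z\in C(X)$. Hence $\omega(X,YZ)=\omega(X,Y)$.

Let $X$ and $Y$ not commute. Then $X^m$ is conjugate to $C^k$ for a period $C$ and some $k$ with $|k|\ge m>K$, and $Y$ does not commute with $X^m$. By Lemma \ref{book} (3), after a simultaneous conjugation of $X$ and $Y$ we have
\begin{equation}\label{AB}
[X^m,Y]=A^l,\qquad X^m=B
\end{equation}
in $\Gamma$, where $A$ is a period of some rank $i$, $1\le|l|\le K$ and $|B|<di$. By Lemma \ref{Gamma} (3), $B\notin\gp A$ in $\Gamma$, and therefore also in $G(i-1)$. Conjugating further by a power of $A$, we may assume that $B\in{\cal Y}_A$.

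Let $\rho(A,l,B)\in M$ be the image of the word $W(A^l,B)$. For preimages $g,g'\in E$ of $X,Y$, the equalities (\ref{AB}) give $[g^m,g']=A^lc$ and $g^m=Bc'$ with $c,c'\in M$. The exponent sums of $W$ are $s$ and $0$, and so
\begin{equation}\label{rho}
\omega(X,Y)=\rho(A,l,B)\,c^{\,s}.
\end{equation}
In particular, this value lies in $M$. Being central, it is not affected by the conjugations we made, and (2) follows.

For every equivalence class fix one triple $(A,l,B)$ obtained in this way. Different classes get different triples. Indeed, $B=X^m$ determines $X$ by Lemma \ref{Gamma} (2). Then $A^l$ determines $YX^mY^{-1}$, that is, the coset $YC(X^m)=YC(X)$.

We have no control over the element $c$ in (\ref{rho}), but it disappears modulo a prime $q$ dividing $s$. By Lemmas \ref{R} and \ref{book} (4), the elements $\rho(A,l,B)$ form a basis of the free abelian group $M$. So the values of $\omega$ on different classes map to different elements of a basis of the vector space $M/M^q$. Suppose that these values satisfied a nontrivial integral relation. Since $M$ is torsion-free, we could make its coefficients coprime, and the relation would remain nontrivial modulo $q$. This contradiction proves (3).
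\endproof

\begin{theorem}\label{values}
Let $D$ be a divisible abelian group. Let $\varphi\colon\Gamma\times\Gamma\to D$ be any function which is trivial on commuting pairs and constant on every equivalence class of noncommuting pairs. Then there is an $r$-generated central extension $G$ of $\Gamma$, whose kernel is a subgroup of $D$, such that
$$w(g,g')=\varphi(X,Y)$$
for all $g,g'\in G$, where $X$ and $Y$ are the images of $g$ and $g'$ in $\Gamma$.
\end{theorem}

\proof
By Lemma \ref{indep}, the rule $\omega(X,Y)\mapsto\varphi(X,Y)$ defines a homomorphism from a subgroup of $M$ to $D$. Since $D$ is divisible, it extends to a homomorphism $\psi\colon M\to D$. The group $G=E/\ker\psi$ has the required properties.
\endproof

\begin{rk}
The conditions on $\varphi$ are also necessary. The first paragraph of the proof of Lemma \ref{indep} applies to any central extension of $\Gamma$, and central values of a word are invariant under simultaneous conjugation of the arguments.
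\end{rk}

{\bf Proof of Theorem \ref{Q}.} (1) Let $Q$ be an $r$-generated noncyclic finite group of exponent $e$. By Lemma \ref{Gamma} (1), there is an epimorphism $f\colon\Gamma=\Gamma(r,e)\to Q$. For $a,b\in Q$, put $\chi(a,b)=1$ if $\gp a$ is maximal among the cyclic subgroups of $Q$ and $b\notin\gp a$. Put $\chi(a,b)=0$ otherwise. Both values occur, because $Q$ is not cyclic. Define a function with values in the additive group $D=\mathbb Q$ by
$$\varphi(X,Y)=\chi(f(X),f(Y)).$$

This function is invariant under simultaneous conjugation. If $\gp{f(X)}$ is not a maximal cyclic subgroup, then $\varphi(X,Y)=0$ for all $Y$. If it is maximal, then $X\ne1$, and the cyclic group $f(C(X))$ contains $f(X)$ and so equals $\gp{f(X)}$. In both cases $\varphi(X,YZ)=\varphi(X,Y)$ and $\varphi(X,Z)=0$ for all $Z\in C(X)$. Thus Theorem \ref{values} applies to $\varphi$.

The resulting group $G$ is torsion-free, since $\Gamma$ and $\mathbb Q$ are. Let $z\in G$ be the central element corresponding to $1\in\mathbb Q$, and let $H$ be the kernel of the composition $G\to\Gamma\to Q$. Identifying $G/H$ with $Q$, we have
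\begin{equation}\label{z}
w(g,g')=z^{\chi(gH,\,g'H)}\qquad\mbox{for all }g,g'\in G.
\end{equation}
Hence the values of $w$ are $1$ and $z$, and they depend only on the cosets of $H$. The latter means that $H\le w^*(G)$.

(2) Let $G=\gp gH$ and $q=|Q|$. Since $H$ is marginal, every value of $w$ is attained on powers of $g$. Therefore $w(G)$ is generated by the elements $g^{\sigma_i}$, where $\sigma_i$ is the exponent sum of $x_i$ in $w$. As $g^q\in H$, we have $g^{q\sigma_i}=w(1,\dots,g^q,\dots,1)=1$. So $w(G)$ is cyclic of order dividing $q$. $\Box$

\bigskip

{\bf Proof of Theorem \ref{main}.} Take for $Q$ the noncyclic group of order $4$, so that $r=e=2$. Then $w(G)=\gp z$ is infinite cyclic, and (\ref{z}) says that $w(g,g')=z$ precisely when the images of $g$ and $g'$ generate $Q$. If $g\notin H$, then there is $g'$ such that $w(g,g')=z\ne1=w(1,g')$. Hence $w^*(G)=H$, and this subgroup has index $4$. $\Box$

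\bigskip

Even when $w(G)$ is finite, its order is not controlled by the word and the index.

\begin{cy}
There is a word $w$ such that for every integer $q\ge2$, some $2$-generated group has marginal subgroup of index $4$ and verbal subgroup of order $q$.
\end{cy}

\proof
Formula (\ref{z}) and the proof of Theorem \ref{main} remain valid in $G/\gp{z^q}$.
\endproof

\section{Relatively free groups}

{\bf Proof of Theorem \ref{div}.} Let $\Gamma=\Gamma(2,2)$. It has a noncyclic quotient and cyclic centralizers, so it is not abelian. For $X\ne1$, denote by $\nu(X)$ the index of $\gp X$ in the infinite cyclic group $C(X)$. This index is invariant under conjugation, and $\nu(X^k)=k\nu(X)$ for $k\ge1$. Define $\varphi\colon\Gamma\times\Gamma\to\mathbb Q$ by
$$\varphi(X,Y)=\begin{cases}1/\nu(X),& XY\ne YX,\\ 0,& XY=YX.\end{cases}$$
By Lemma \ref{Gamma} (2), $k\varphi(X^k,Y)=\varphi(X,Y)$ for all $X$, $Y$ and $k\ge1$. Hence the group $G$ provided by Theorem \ref{values} satisfies the identities
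\begin{equation}\label{ids}
[w(x,y),t]=1,\qquad w(x^k,y)^k=w(x,y)\quad(k=2,3,\dots).
\end{equation}
Also $G$ is torsion-free, and $w(G)\ne\{1\}$.

Let $L$ be a free group of rank at least $2$ in the variety generated by $G$. Then $w(L)\ne\{1\}$. By (\ref{ids}), the subgroup $w(L)$ is central, and each of its generators has roots of all degrees in $w(L)$. So $w(L)$ is a divisible abelian group. It is torsion-free because $L$ embeds in a Cartesian power of $G$. Therefore it is a direct sum of copies of $\mathbb Q$. $\Box$

\bigskip

For Theorem \ref{mult} we need a variant of the usual commutator calculation for central extensions of perfect groups.

\begin{lemma}\label{H2}
Let $N\le R$ be normal subgroups of a free group $F$ of finite rank. Suppose that $R$ has finite index and $R=N[R,R]$. Then the Schur multiplier of $F/[N,R]$ is finitely generated.
\end{lemma}

\proof
Put $S=[N,R]$. Since $S\le[F,F]$, the multiplier equals $S/[S,F]$ by Hopf's formula. So it suffices to show that the abelian group $S/[S,R]$ is finitely generated.

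The commutator map $N\times R\to S/[S,R]$ is a homomorphism in each argument, and so it depends only on the coset of the second argument modulo $[R,R]$. The group $R$ is finitely generated and $R=N[R,R]$. Hence some elements $a_1,\dots,a_t$ of $N$ generate $R$ modulo $[R,R]$, and $S/[S,R]$ is generated by the commutators $[a,a_j]$ with $a\in N$. But $[a,a_j]=[a_j,a]^{-1}$, where $a_j\in N$ and $a\in R$. Applying the same reduction to $a$, we see that the finitely many commutators $[a_j,a_i]$ generate $S/[S,R]$.
\endproof

{\bf Proof of Theorem \ref{mult}.} Let $F$ be free of rank $2$, let $p$ be a sufficiently large prime, and let $N=F^p$. We use the following properties of the free Burnside group $F/N$ (\cite{O89}, \S19 and Theorem 26.5). It is not finitely presented, and in particular it is infinite. The subgroup $N$ is the union of an ascending chain of normal subgroups $N_i$, each the normal closure of a finite set, such that the centralizers of nontrivial elements in $F/N_i$ are cyclic.

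By Kostrikin's theorem \cite{Ko}, there is a largest finite $2$-generated group of exponent $p$. In other words, there is a smallest normal subgroup $R$ of finite index in $F$ containing $N$. For every endomorphism $\tau$ of $F$, the subgroup $\tau^{-1}(R)$ is normal, has finite index and contains $N$. So $R\le\tau^{-1}(R)$, that is, $R$ is fully invariant. Hence $S=[N,R]$ is fully invariant too, and $F/S$ is a relatively free group of rank $2$.

The group $R/N[R,R]$ is a finitely generated abelian group of exponent dividing $p$, and so it is finite. The minimality of $R$ gives $R=N[R,R]$. By Lemma \ref{H2}, the Schur multiplier of $F/S$ is finitely generated.

Suppose that $F/S$ is finitely presented. Then $S\le N_i$ for some $i$, and so $R/N_i$ centralizes $N/N_i$. The latter subgroup is nontrivial, because $F/N$ is not finitely presented. Therefore $R/N_i$ is cyclic. Then $R/N$ has order at most $p$, and $F/N$ is finite. This contradiction completes the proof. $\Box$

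\end{document}
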